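\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{def1}[thm]{Definition}

\newcommand{\ra}{\rightarrow}
\newcommand{\mc}{\mathcal}
\newcommand{\mb}{\mathbb}
\newcommand{\mbf}{\boldsymbol}
\newcommand{\pat}{\operatorname{pat}}

\begin{document}
\title[The Longest Run with Equally Many Divisors]{On the Longest Run of Consecutive Integers with Equally Many Divisors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $K(x)$ denote the length of the longest run of consecutive integers up to $x$ that all have the same number of divisors. Erd\H{o}s and Mirsky asked in 1952 for an estimate of $K(x)$. Writing $\log_j$ for the $j$th iterated logarithm, we prove that
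\begin{equation*}
K(x) \gg \frac{\log_2 x}{\log_3 x \log_4 x}.
\end{equation*}
This is a \emph{quantitative} form of Erd\H{o}s' conjecture that $K(x) \ra \infty$. More generally, on runs of this length we prescribe the differences of any additive function that depends only on the exponents in the prime factorization, provided that it does not determine $\Omega(n)$ modulo a prime. Our main input is a colouring theorem for the arithmetic Kakeya sets of Green and Ruzsa. As a further application, we show that $(-1)^{\omega(n)}$ exhibits every sign pattern of length $c\log_2 x/\log_4 x$ between $x$ and $2x$.
\end{abstract}
\maketitle

\section{Introduction}
\subsection{On a Problem of Erd\H{o}s and Mirsky}
Let $\tau$ denote the divisor function. The equation $\tau(n) = \tau(n+1)$, proposed by Erd\H{o}s and Mirsky \cite{EM}, is by now well understood. Heath-Brown \cite{HB}, building on work of Spiro \cite{Spi}, showed that it has infinitely many solutions. The number of solutions up to $x$ is $\gg x(\log_2 x)^{-3}$ by a theorem of Hildebrand \cite{Hil}, and $\ll x(\log_2 x)^{-\frac12}$ by a theorem of Erd\H{o}s, Pomerance and S\'{a}rk\"{o}zy \cite{EPS}. Mangerel \cite{Man} studied a truncated form of the equation by means of the bivariate Erd\H{o}s-Kac theorem, and Tao and Ter\"{a}v\"{a}inen \cite{TT} recently obtained an asymptotic formula at almost all scales.

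Erd\H{o}s and Mirsky also raised the problem of estimating
\begin{equation*}
K(x) := \max\{k : \tau(n+1) = \cdots = \tau(n+k) \text{ for some } 0 \leq n \leq x-k\},
\end{equation*}
which they described as ``one of exceptional difficulty''. The basic conjecture is the following (see Section B18 of \cite{Guy}).

\begin{conj}[Erd\H{o}s]\label{CONJ}
We have $K(x) \ra \infty$ as $x \ra \infty$.
\end{conj}

The published estimates for $K(x)$ are upper bounds. The best of them,
\begin{equation}\label{UPPER}
\log K(x) \ll (\log x\log_2 x)^{\frac13},
\end{equation}
is due to Sp\u{a}taru \cite{Spa}, with a contribution of Granville; see also \cite{LV}. In the other direction, computer searches have produced a run of length $20$ \cite{OEIS}. We shall prove the following lower bound.

\begin{thm}\label{RUN}
For all sufficiently large $x$,
\begin{equation}\label{LOWER}
K(x) \gg \frac{\log_2 x}{\log_3 x\log_4 x}.
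\end{equation}
Equivalently, there is an absolute constant $C$ such that for every large $k$, the equations $\tau(n+1) = \cdots = \tau(n+k)$ have a solution with
\begin{equation*}
n \leq \exp\exp\left(Ck\log k\log_2 k\right).
\end{equation*}
\end{thm}

\begin{rem}
Heath-Brown's method rests on sets of integers in which the difference of any two elements divides both of them. Such a set turns any coincidence supplied by the pigeonhole principle into a coincidence at consecutive integers. The same holds for the systems of linear forms used later for $\omega$ \cite{SP}, for exponent patterns \cite{GGPY} and for the ratios $\tau(n+1)/\tau(n)$ \cite{Ebe}.

Nothing this simple can work for three consecutive integers. Indeed, a completely multiplicative function with values $\pm 1$ that equals $\left(\frac{n}{3}\right)$ whenever $3 \nmid n$ is never constant on such a triple. Our proof of Theorem \ref{RUN} therefore has to exploit the fact that $\tau$ is \emph{not} completely multiplicative.
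\end{rem}

\subsection{Joint Values at a Growing Number of Shifts}
Let $\omega(n)$ and $\Omega(n)$ count the prime factors of $n$ without and with multiplicity, respectively. The multivariate Erd\H{o}s-Kac theorem describes the vector $(\omega(n+1),\ldots,\omega(n+k))$ at the scale $\sqrt{\log_2 x}$. It does not say whether a given vector of differences, or even a given vector of parities, is ever attained. For $k = 2$ such local questions are addressed in \cite{Tao}, \cite{TT}, \cite{And} and \cite{OAI}. Our method gives information of this kind when $k$ grows almost as fast as $\log_2 x$.

\begin{thm}\label{PATTERNS}
There is an absolute constant $c > 0$ such that the following hold for all sufficiently large $x$. \\
a) Let $k \leq c\log_2 x/(\log_3 x\log_4 x)$, and let $b_i$ and $t_i$ be integers with $1 \leq b_i \leq \log_2 x$ and $|t_i| \leq \log_2 x$, for $1 \leq i \leq k$. Then there are $n \in (x,2x-k]$, $T \in \mb{Q}$ and $W \in \mb{Z}$ such that
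\begin{equation*}
\tau(n+i) = Tb_i \quad\text{and}\quad \omega(n+i) = W + t_i \qquad (1 \leq i \leq k).
\end{equation*}
b) Let $k \leq c\log_2 x/\log_4 x$ and $\epsilon_1,\ldots,\epsilon_k \in \{-1,1\}$. Then there is an $n \in (x,2x-k]$ such that $(-1)^{\omega(n+i)} = \epsilon_i$ for all $1 \leq i \leq k$.
\end{thm}

Both theorems are special cases of Theorem \ref{GENERAL} below, which applies to a general class of additive functions.

Let us sketch the argument for $\omega$. Suppose that $D \mid N$ and put $n := N/D$. Then
\begin{equation}\label{IDEA}
\omega(n+i) = \omega(N+iD) - \omega(D) + \omega\left((D,n+i)\right).
\end{equation}
We have no control over the first term on the right, and we regard it as an unknown \emph{colour} of the integer $N+iD$. The second term is the same for all $i$. If $D$ has many prime factors then the third term can be set, separately for each $i$, by a congruence condition on $N$. We may thus guess in advance the colours along the progression $N+D,\ldots,N+kD$, and arrange for the third term to cancel our guess. If the guess is right then $\omega$ is constant on $n+1,\ldots,n+k$.

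Progressions with coprime differences can be given independent guesses. If there are far more progressions than there are points in their union then a random system of guesses is right somewhere for \emph{every} colouring. We therefore need a small set that contains $k$-term progressions with many distinct differences. This is the subject of the arithmetic Kakeya problem, and we use a construction of Green and Ruzsa \cite{GR}. With $R$ colours, it allows us to make do with $\exp(O(k\log R\log_2 k))$ progressions, and this determines the bound \eqref{LOWER}.

\begin{rem}
Several of the ingredients have precedents. The passage from $n+i$ to $N+iD$ goes back to \cite{HB}, and is central to Tao's work on Chowla's conjecture \cite{Tao}. Tao and Ter\"{a}v\"{a}inen \cite{TT} use the Chinese remainder theorem to make many such dilates overlap, in their proof that $\sum_n \omega(n)2^{-n}$ is irrational. Green and Ruzsa use it to place the progressions of a Kakeya set on multiples of their differences (see Proposition 4.1 of \cite{GR}). Adjusting $\tau$ by auxiliary prime powers is a feature of \cite{HB}, \cite{GGPY} and \cite{Ebe}. Finally, the sets of Green and Ruzsa were recently applied by Dahia \cite{Dah} to Szemer\'{e}di's theorem with random differences.
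\end{rem}

\begin{rem}
Our results fall short of the expected truth in three respects. First, the gap between \eqref{UPPER} and \eqref{LOWER} is large, and our method cannot give runs longer than $O(\log_2 x)$ (see Remark \ref{LIMIT}). Second, for fixed $k$ we do not obtain the expected order of magnitude $x(\log_2 x)^{-\frac{k-1}{2}}$ for the number of runs. Third, the last term in \eqref{IDEA} has no counterpart for $\Omega$, so we prove nothing about the Liouville function or Chowla's conjecture.
\end{rem}

\subsection{Notation and Conventions}
The letters $p$ and $q$ are reserved for primes, and $p^j \| n$ means that $p^j$ is the exact power of $p$ dividing $n$. All logarithms are natural, and $\log_j$ denotes the $j$-fold iterate of $\log$. Implied constants are absolute unless a subscript indicates otherwise. The parameter $x$ is taken to be large in terms of the additive function under discussion.

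\section{Exponent Patterns and Flexible Additive Functions}
In this section we describe the functions to which our method applies, and state the general theorem.

Let $\mc{A}$ be the free abelian group with basis $\mbf{e}_1,\mbf{e}_2,\ldots$, and put $\mbf{e}_0 := \mbf{0}$. The \emph{exponent pattern} of $n \in \mb{N}$ is
\begin{equation*}
\pat(n) := \sum_{p^j \| n} \mbf{e}_j \in \mc{A}.
\end{equation*}
Let $G$ be an abelian group. We call an additive function $f : \mb{N} \ra G$ \emph{prime-independent} if $f(p^j)$ depends only on $j$. Such a function induces a homomorphism $\mc{A} \ra G$, sending $\mbf{e}_j$ to $f(p^j)$, which we also denote by $f$. Thus $f(n) = f(\pat(n))$. For $\mbf{v} = \sum_j v_j\mbf{e}_j$ we have $\Omega(\mbf{v}) = \sum_j jv_j$, and we set $\|\mbf{v}\| := \sum_j j|v_j|$.

\begin{def1}
A prime-independent additive function $f$ is \emph{flexible} if there is a $\mbf{u} \in \mc{A}$ such that $f(\mbf{u}) = 0$ and $\Omega(\mbf{u}) = 1$.
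\end{def1}

Since $\Omega(\ker f)$ is a subgroup of $\mb{Z}$, the function $f$ fails to be flexible precisely when this subgroup lies in $q\mb{Z}$ for some prime $q$. This happens if, and only if, some homomorphism $f(\mc{A}) \ra \mb{Z}/q\mb{Z}$ sends $f(n)$ to $\Omega(n) \bmod q$ for all $n$.

\begin{prop}\label{EXAMPLES}
The functions $(\log\tau,\omega) : \mb{N} \ra \mb{R} \times \mb{Z}$ and $\omega \bmod 2 : \mb{N} \ra \mb{Z}/2\mb{Z}$ are flexible.
\end{prop}
\begin{proof}
For $p \neq q$, the integers $pq^5$ and $p^2q^3$ both have twelve divisors and two distinct prime factors, while $\Omega(pq^5) - \Omega(p^2q^3) = 1$. We may therefore take $\mbf{u} := \mbf{e}_1 + \mbf{e}_5 - \mbf{e}_2 - \mbf{e}_3$ in both cases.
\end{proof}

\begin{thm}\label{GENERAL}
Let $f$ be flexible. There is a constant $c = c(f) > 0$ such that the following holds for all sufficiently large $x$. Suppose that either \\
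a) $k \leq c\log_2 x/(\log_3 x\log_4 x)$, or \\
b) $f(\mbf{e}_1)$ has finite order and $k \leq c\log_2 x/\log_4 x$. \\
Let $\mbf{w}_1,\ldots,\mbf{w}_k \in \mc{A}$ satisfy $\|\mbf{w}_i\| \leq (\log_2 x)^2$. Then
\begin{equation}\label{TARGET}
f(n+1) - f(\mbf{w}_1) = f(n+2) - f(\mbf{w}_2) = \cdots = f(n+k) - f(\mbf{w}_k)
\end{equation}
for at least $x\exp\big(-(\log x)^{\frac34}\big)$ integers $n \in \big(x,\,x+xe^{-\sqrt{\log x}}\big]$.
\end{thm}

\begin{rem}
For each fixed $J \geq 1$, the function $\pat(n)$ modulo $\mbf{e}_{J+1} - \mbf{e}_J$ is flexible. Hence there are runs of the length in \eqref{LOWER} whose members have \emph{identical} exponent patterns, once the two exponents $J$ and $J+1$ are counted as the same.
\end{rem}

The analogue for exponent patterns of the last term in \eqref{IDEA} is given by the vectors
\begin{equation*}
\mbf{\delta}_j := \mbf{e}_1 + \mbf{e}_j - \mbf{e}_{j+1} \qquad (j \geq 1).
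\end{equation*}
Indeed, suppose that $D,m \in \mb{N}$ and that $q \| D$ for every prime $q \mid (D,m)$. Comparing the contributions of each prime, we find that
\begin{equation}\label{DEFECT}
\pat(m) = \pat(Dm) - \pat(D) + \sum_{j \geq 1} \left|\{q : q \mid D,\ q^j \| m\}\right| \mbf{\delta}_j.
\end{equation}
The next lemma shows that, up to a fixed translation, the last sum can be made equal to any given vector in the kernel of $\Omega$.

\begin{lem}\label{SPAN}
Let $B \in \mb{N}$ and put $\mbf{\kappa}_B := B\sum_{j \leq B}\mbf{\delta}_j$. If $\mbf{v} \in \mc{A}$ satisfies $\Omega(\mbf{v}) = 0$ and $\|\mbf{v}\| \leq B$ then there are integers $0 \leq m_j \leq 2B$ such that
\begin{equation*}
\mbf{v} + \mbf{\kappa}_B = \sum_{j \leq B} m_j\mbf{\delta}_j.
\end{equation*}
\end{lem}
\begin{proof}
By telescoping, $l\mbf{e}_1 - \mbf{e}_l = \sum_{j < l}\mbf{\delta}_j$ for each $l \geq 1$. As $\Omega(\mbf{v}) = 0$, it follows that
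\begin{equation*}
\mbf{v} = \sum_{l \geq 1} v_l(\mbf{e}_l - l\mbf{e}_1) = -\sum_{j \geq 1}\Big(\sum_{l > j} v_l\Big)\mbf{\delta}_j.
\end{equation*}
Since $\|\mbf{v}\| \leq B$, the inner sum has absolute value at most $B$, and it vanishes when $j \geq B$. We take $m_j := B - \sum_{l > j} v_l$.
\end{proof}

\section{A Colouring Theorem for Arithmetic Kakeya Sets}
This section is purely combinatorial. By a \emph{$k$-system of size $E$} we shall mean a sequence of integers $y_0,\ldots,y_{E-1} \in [0,E)$. With such a system we associate the points
\begin{equation*}
s(d,i) := (i,\,y_d + id) \in \mb{Z}^2 \qquad (0 \leq d < E,\ 1 \leq i \leq k),
\end{equation*}
and we call the set $Y$ of all these points its \emph{support}. For each $d$, the points $s(d,1),\ldots,s(d,k)$ form an arithmetic progression with difference $(1,d)$.

The following lemma is due to Green and Ruzsa (see Section 5 of \cite{GR}). We repeat their construction because we need bounds that are uniform in $k$.

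\begin{lem}\label{KAKEYA}
Let $k \geq 16$ and $\Lambda \geq k$. There is a $k$-system whose size $E$ and support $Y$ satisfy
\begin{equation*}
|Y| \leq E/\Lambda \quad\text{and}\quad \log E \ll \log\Lambda\log_2 k.
\end{equation*}
\end{lem}
\begin{proof}
Let $M$ be the product of the first $\nu := \lceil 5\log k\rceil$ odd primes, so that $\log M \ll \log k\log_2 k$. For $0 \leq a < M$ let $r(a) \in [0,M)$ be the residue of $a^2$ modulo $M$.

Fix $1 \leq i \leq k$. For each $p \mid M$ we have
\begin{equation*}
4(r(a) + ia) \equiv (2a+i)^2 - i^2 \pmod{p}.
\end{equation*}
Thus, as $a$ varies, $r(a) + ia$ occupies at most $(p+1)/2 \leq 2p/3$ classes modulo $p$, and hence at most $(2/3)^{\nu}M \leq Mk^{-2}$ classes modulo $M$. Since $0 \leq r(a) + ia < (k+1)M$, we obtain
\begin{equation}\label{DIGIT}
|\{r(a) + ia : 0 \leq a < M\}| \leq (k+1)Mk^{-2} \leq Mk^{-\frac12}.
\end{equation}

Now put $h := \lceil 2 + 2\log\Lambda/\log k\rceil$ and $E := M^h$. Write each $0 \leq d < E$ in base $M$ as $d = \sum_{0 \leq l < h} a_lM^l$, and define $y_d := \sum_{0 \leq l < h} r(a_l)M^l$. Then $0 \leq y_d < E$, and
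\begin{equation*}
y_d + id = \sum_{0 \leq l < h}\left(r(a_l) + ia_l\right)M^l.
\end{equation*}
By \eqref{DIGIT}, this takes at most $Ek^{-\frac{h}{2}}$ values for each $i$. Therefore $|Y| \leq Ek^{1-\frac{h}{2}} \leq E/\Lambda$. Finally, $h \leq 5\log\Lambda/\log k$, so that $\log E = h\log M \ll \log\Lambda\log_2 k$.
\end{proof}

We next attach to each progression a guess for its colours.

\begin{prop}\label{COLOUR}
Let $k \geq 16$ and $R \geq 2$ be integers, and put $\mc{C} := \{0,1,\ldots,R-1\}$. There is a $k$-system, with support $Y$ and size $E$ satisfying
\begin{equation}\label{ESIZE}
E \geq 2^k \quad\text{and}\quad \log E \ll k\log R\log_2 k,
\end{equation}
and there are elements $g(d,i) \in \mc{C}$, for $0 \leq d < E$ and $1 \leq i \leq k$, with the following properties: \\
i) $|Y| \leq E$; \\
ii) for every map $\chi : Y \ra \mc{C}$ there is a $d$ such that
\begin{equation}\label{MATCH}
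\chi(s(d,i)) = g(d,i) \quad \text{for all } 1 \leq i \leq k.
\end{equation}
\end{prop}
\begin{proof}
Apply Lemma \ref{KAKEYA} with $\Lambda := R^{k+1}$. Then $E \geq R^{k+1}|Y|$, and both \eqref{ESIZE} and i) follow.

Choose the $g(d,i)$ independently and uniformly at random from $\mc{C}$. For a fixed map $\chi$, the $E$ events \eqref{MATCH} are independent, and each has probability $R^{-k}$. The probability that none of them occurs is
\begin{equation*}
\left(1 - R^{-k}\right)^E \leq \exp\left(-ER^{-k}\right) \leq e^{-R|Y|}.
\end{equation*}
There are $R^{|Y|}$ maps $\chi$, so ii) fails with probability at most $(Re^{-R})^{|Y|} < 1$.
\end{proof}

\section{Realizing a System of Progressions in the Integers}
In this section we map a $k$-system into $\mb{N}$ in such a way that each of its progressions becomes a dilate of a run of consecutive integers. The exponent pattern of each member of the $d$th run will be the sum of three terms. The first depends only on $d$, the second is prescribed in advance, and the third depends only on the corresponding point of $Y$.

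\begin{prop}\label{REALIZE}
Let a $k$-system of size $E$ and support $Y$ be given, with $16 \leq k \leq E$ and $|Y| \leq E$. Let $A \geq 3$, and let $B \leq E$ be a positive integer. For $0 \leq d < E$ and $1 \leq i \leq k$, let $\mbf{v}_{d,i} \in \mc{A}$ satisfy $\Omega(\mbf{v}_{d,i}) = 0$ and $\|\mbf{v}_{d,i}\| \leq B$.

Then there are positive integers $\alpha,\beta,Q,N_1$, positive divisors $M_s$ of $Q$ for $s \in Y$, and vectors $\mbf{r}_d \in \mc{A}$ for $0 \leq d < E$, with the following properties. Put $D_d := \alpha + \beta d$, and put $c_s := \alpha i + \beta y$ for $s = (i,y) \in Y$. \\
i) We have $\alpha \geq A\beta E$. The integer $Q$ is divisible by $(8E)!$ and by every $D_d$, and
\begin{equation*}
\log Q \ll E^{11}(\log A)^{\frac65}.
\end{equation*}
ii) For every positive integer $N \equiv N_1 \pmod{Q}$, the numbers
\begin{equation*}
n_d := \frac{N + \beta y_d}{D_d} \quad\text{and}\quad \ell_s := \frac{N + c_s}{M_s}
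\end{equation*}
are positive integers, each $\ell_s$ is coprime to $Q$, and for all $d$ and $i$ we have
\begin{equation}\label{THREE}
\pat(n_d + i) = \mbf{r}_d + \mbf{v}_{d,i} + \pat(\ell_{s(d,i)}).
\end{equation}
\end{prop}
\begin{proof}
Whatever the values of $\alpha$ and $\beta$, we have $c_{s(d,i)} = \beta y_d + iD_d$, and therefore
\begin{equation}\label{DILATE}
N + c_{s(d,i)} = D_d(n_d + i).
\end{equation}
We make our choices in three steps.

\emph{Step 1: the differences.} By Lemma \ref{SPAN}, we can write
\begin{equation}\label{MULT}
\mbf{v}_{d,i} + \mbf{\kappa}_B = \sum_{j \leq B} m_j(d,i)\mbf{\delta}_j, \qquad 0 \leq m_j(d,i) \leq 2B.
\end{equation}
Choose pairwise disjoint sets $\mc{P}(d,i,j)$ of primes greater than $E$, with $|\mc{P}(d,i,j)| = m_j(d,i)$. At most $2E^4$ primes are needed in total, so we may take all of them to be $\ll E^5$.

Put $\beta := E!$, and let $\alpha$ be the least integer exceeding $2A\beta E^2$ such that
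\begin{equation*}
\alpha \equiv 1 \pmod{\beta}, \qquad \alpha + \beta d \equiv q \pmod{q^2} \quad \text{for all } q \in \mc{P}(d,i,j) \text{ and all } d,i,j.
\end{equation*}
The moduli here are pairwise coprime, so $\alpha$ exists and $\log\alpha \ll E^5\log A$.

By construction, $q \| D_d$ for each $q \in \mc{P}(d,i,j)$. Since $D_d \equiv 1 \pmod{E!}$, every prime factor of $D_d$ exceeds $E$. A common prime factor of $D_d$ and $D_{d'}$, with $d \neq d'$, would divide $\beta(d-d')$ and so would be at most $E$. Hence the $D_d$ are pairwise coprime.

If $(i,y) \in Y$ then $0 \leq y < (k+1)E \leq 2E^2$, so that $0 \leq \beta y < \alpha$. It follows that the integers $c_s$, for $s \in Y$, are distinct and lie in $[1,2\alpha E]$. We also have $D_d \leq 2\alpha$.

\emph{Step 2: the common factors of $D_d$ and $n_d+i$.} For each $d$, choose an integer $z_d$ such that
\begin{align*}
z_d &\equiv q^j - i \pmod{q^{j+1}} &&\text{for all } q \in \mc{P}(d,i,j) \text{ and all } i,j,\\
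z_d &\equiv 0 \pmod{p} &&\text{for every other prime } p \mid D_d.
\end{align*}
Each of these moduli divides $D_d^{B+1}$. Put $Q_1 := \prod_d D_d^{B+2}$. As the $D_d$ are pairwise coprime, there is an $N_0 \in [1,Q_1]$ with
\begin{equation*}
N_0 + \beta y_d \equiv D_dz_d \pmod{D_d^{B+2}} \qquad (0 \leq d < E).
\end{equation*}
We note that $\log Q_1 \ll E^7\log A$.

Let $N \equiv N_0 \pmod{Q_1}$ be positive. Then $n_d$ is a positive integer, and $n_d \equiv z_d \pmod{D_d^{B+1}}$. Recall that all prime factors of $D_d$ exceed $k$. Hence a prime $q \in \mc{P}(d,i,j)$ satisfies $q^j \| n_d + i$ and divides no other member of the run $n_d+1,\ldots,n_d+k$, while the remaining prime factors of $D_d$ divide no member of this run. We may thus apply \eqref{DEFECT} with $D = D_d$ and $m = n_d+i$. Together with \eqref{DILATE} and \eqref{MULT}, this gives
\begin{equation}\label{STEP2}
\pat(n_d+i) = \pat(N + c_{s(d,i)}) - \pat(D_d) + \mbf{\kappa}_B + \mbf{v}_{d,i}.
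\end{equation}

\emph{Step 3: equalizing the known factors of the integers $N+c_s$.} Put $U_s := N_0 + c_s$ and
\begin{equation*}
Q_2 := (8E)!\,Q_1\prod_{s \in Y}U_s^2\prod_{\substack{s,s' \in Y \\ s \neq s'}}|c_s - c_{s'}|.
\end{equation*}
Then $\log Q_2 \ll X$, where $X := E^8\log A$. Let $\mbf{\sigma} := \sum_{s \in Y}\pat(U_s)$. Each of the vectors $\mbf{\sigma} - \pat(U_s)$ has non-negative coordinates, and has norm at most $\Omega(Q_2) \ll X$. We can therefore find positive integers $V_s$, coprime to each other and to $Q_2$, such that
\begin{equation}\label{EQUAL}
\pat(U_s) + \pat(V_s) = \mbf{\sigma} \qquad (s \in Y).
\end{equation}
This requires $O(EX)$ primes, counted with multiplicity, and only $O(X)$ primes divide $Q_2$. So we may build the $V_s$ from the first $O(EX)$ primes. Setting
\begin{equation*}
Q := Q_2\prod_{s \in Y}V_s^2 \quad\text{and}\quad M_s := U_sV_s,
\end{equation*}
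we have $M_s \mid Q$ and $\log Q \ll EX\log(EX) \ll E^{11}(\log A)^{\frac65}$. This proves i).

Finally, choose $N_1 \geq 1$ such that
\begin{equation*}
N_1 \equiv N_0 \pmod{Q_2}, \qquad N_1 + c_s \equiv V_s \pmod{V_s^2} \quad (s \in Y),
\end{equation*}
and let $N \equiv N_1 \pmod{Q}$ be positive. The coprime integers $U_s$ and $V_s$ both divide $N+c_s$, so $\ell_s$ is a positive integer. To see that $(\ell_s,Q) = 1$, we treat the factors of $Q$ in turn.
\begin{itemize}
\item We have $(N+c_s)/U_s \equiv 1 \pmod{Q_2/U_s}$. Since $U_s^2 \mid Q_2$, this modulus has the same prime factors as $Q_2$. Thus $(\ell_s,Q_2) = 1$.
\item We have $(N+c_s)/V_s \equiv 1 \pmod{V_s}$. Thus $(\ell_s,V_s) = 1$.
\item If $s' \neq s$ then $N + c_s \equiv c_s - c_{s'} \pmod{V_{s'}}$. The difference $c_s - c_{s'}$ divides $Q_2$, which is coprime to $V_{s'}$. Thus $(\ell_s,V_{s'}) = 1$.
\end{itemize}
In particular, $U_s$, $V_s$ and $\ell_s$ are pairwise coprime, and \eqref{EQUAL} yields $\pat(N+c_s) = \mbf{\sigma} + \pat(\ell_s)$. Inserting this into \eqref{STEP2}, we obtain \eqref{THREE} with $\mbf{r}_d := \mbf{\sigma} - \pat(D_d) + \mbf{\kappa}_B$.
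\end{proof}

\section{A Sieve Estimate for the Cofactors}
It remains to limit the number of possibilities for the patterns $\pat(\ell_s)$. The number of colours enters \eqref{ESIZE} only through its logarithm, so a crude estimate is enough.

\begin{lem}\label{COFACTOR}
Let $x$ be sufficiently large, let $E \leq (\log x)^{\frac{1}{100}}$ be a positive integer, and let $Q$ be a multiple of $(8E)!$. Let $\mc{F}$ be a family of at most $E$ linear polynomials in $\mb{Z}[t]$ whose leading coefficients divide $Q$. Let $I$ be a set of $T \geq x^{\frac{9}{10}}$ consecutive integers, and suppose that $1 \leq \ell(t) \leq x^{\frac65}$ and $(\ell(t),Q) = 1$ for all $\ell \in \mc{F}$ and $t \in I$. Then for at least $T/2$ values of $t \in I$, every $\ell(t)$ with $\ell \in \mc{F}$ is squarefree and satisfies $\omega(\ell(t)) < 3\log_2 x$.
\end{lem}
\begin{proof}
Fix $\ell \in \mc{F}$. For every $r \in \mb{N}$ we have
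\begin{equation}\label{DIVCOUNT}
|\{t \in I : r \mid \ell(t)\}| \leq \frac{T}{r} + 1.
\end{equation}
Indeed, if $(r,Q) > 1$ then this set is empty, and otherwise it lies in a single class modulo $r$.

If $p^2 \mid \ell(t)$ then $8E < p \leq x^{\frac35}$. By \eqref{DIVCOUNT}, the number of $t \in I$ for which $\ell(t)$ is not squarefree is at most
\begin{equation*}
\sum_{8E < p \leq x^{3/5}}\left(\frac{T}{p^2} + 1\right) \leq \frac{T}{8E} + x^{\frac35} \leq \frac{T}{4E}.
\end{equation*}
Using \eqref{DIVCOUNT} once more, we get
\begin{equation*}
\sum_{t \in I}\tau(\ell(t)) \leq 2\sum_{r \leq x^{3/5}}\left(\frac{T}{r} + 1\right) \ll T\log x.
\end{equation*}
If $\omega(\ell(t)) \geq 3\log_2 x$ then $\tau(\ell(t)) \geq (\log x)^{3\log 2} \geq (\log x)^2$. The number of such $t$ is therefore $O(T/\log x)$, which is at most $T/(4E)$. Summing both bounds over $\ell \in \mc{F}$ proves the lemma.
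\end{proof}

We can now assemble the proof of the general theorem.

\begin{proof}[Proof of Theorem \ref{GENERAL}]
Fix $\mbf{u} \in \mc{A}$ with $f(\mbf{u}) = 0$ and $\Omega(\mbf{u}) = 1$. By appending further vectors $\mbf{w}_i = \mbf{0}$, we may assume that $k$ is the largest integer permitted by a) or b), as the case may be. In case a) put $R := \lceil 3\log_2 x\rceil$. In case b) let $R \geq 2$ be a fixed integer such that $Rf(\mbf{e}_1) = 0$.

Let the $k$-system and the guesses $g(d,i)$ be given by Proposition \ref{COLOUR}. Since $\log_2 k \leq \log_4 x$, in both cases \eqref{ESIZE} gives $\log E \ll_f c\log_2 x$. If $c$ is small enough, we thus have
\begin{equation*}
2^k \leq E \leq (\log x)^{\frac{1}{110}}.
\end{equation*}
For each $d$ and $i$ define
\begin{equation*}
\mbf{v}_{d,i} := \mbf{w}_i - g(d,i)\mbf{e}_1 - \left(\Omega(\mbf{w}_i) - g(d,i)\right)\mbf{u}.
\end{equation*}
Then $\Omega(\mbf{v}_{d,i}) = 0$, and
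\begin{equation}\label{FV}
f(\mbf{v}_{d,i}) = f(\mbf{w}_i) - g(d,i)f(\mbf{e}_1).
\end{equation}
Moreover, $\|\mbf{v}_{d,i}\| \leq B := \lceil(1 + \|\mbf{u}\|)((\log_2 x)^2 + R)\rceil$. Our choice of $k$ ensures that $B \leq 2^k \leq E$ for large $x$.

Put $H := xe^{-\sqrt{\log x}}$, and apply Proposition \ref{REALIZE} with $A := 3x/H$. The resulting modulus satisfies
\begin{equation}\label{QSIZE}
\log Q \ll (\log x)^{\frac{1}{10} + \frac35} = (\log x)^{\frac{7}{10}}.
\end{equation}
Consider the integers $N = N_1 + Qt$ in the range
\begin{equation}\label{NRANGE}
\alpha\left(x + \frac{H}{3}\right) < N \leq \alpha\left(x + \frac{2H}{3}\right).
\end{equation}
As $\alpha \geq 3$, the corresponding values of $t$ form a set $I$ of $T \geq H/(2Q) \geq x^{\frac{9}{10}}$ consecutive integers. Since $\alpha \leq D_d \leq \alpha(1 + 1/A)$ and $0 \leq \beta y_d \leq \alpha$, for each such $N$ and every $d$ we have
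\begin{equation*}
x = \frac{x + H/3}{1 + 1/A} < n_d \leq x + \frac{2H}{3} + 1 \leq x + H.
\end{equation*}
By \eqref{DILATE} and \eqref{QSIZE}, it follows that $\ell_s \leq N + c_s \leq 3xQ \leq x^{\frac65}$ for every $s \in Y$. As a function of $t$, each $\ell_s$ is a linear polynomial with integer coefficients and leading coefficient $Q/M_s$. Lemma \ref{COFACTOR} therefore provides at least $T/2$ values of $N$ in \eqref{NRANGE} for which
\begin{equation}\label{GOOD}
\pat(\ell_s) = \omega(\ell_s)\mbf{e}_1 \quad\text{and}\quad \omega(\ell_s) < 3\log_2 x \qquad (s \in Y).
\end{equation}

Fix one such $N$, and colour each $s \in Y$ by the least non-negative residue $\chi(s)$ of $\omega(\ell_s)$ modulo $R$. In case a) we have $\chi(s) = \omega(\ell_s)$, and in case b) we have $Rf(\mbf{e}_1) = 0$. In either case, \eqref{GOOD} gives $f(\ell_s) = \chi(s)f(\mbf{e}_1)$. By Proposition \ref{COLOUR}, there is a $d$ for which \eqref{MATCH} holds. Applying $f$ to \eqref{THREE} and using \eqref{FV}, we find that for this $d$ and every $1 \leq i \leq k$,
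\begin{align*}
f(n_d + i) &= f(\mbf{r}_d) + f(\mbf{w}_i) + \left(\chi(s(d,i)) - g(d,i)\right)f(\mbf{e}_1) \\
&= f(\mbf{r}_d) + f(\mbf{w}_i).
\end{align*}
Thus $n = n_d$ satisfies \eqref{TARGET}.

Some single value of $d$ serves for at least $T/(2E)$ values of $N$, and for fixed $d$ the map $N \mapsto n_d$ is injective. By \eqref{QSIZE}, the number of solutions of \eqref{TARGET} in $(x,x+H]$ is therefore at least
\begin{equation*}
\frac{H}{4EQ} \geq x\exp\left(-(\log x)^{\frac34}\right). \qedhere
\end{equation*}
\end{proof}

\begin{rem}\label{LIMIT}
Property ii) of Proposition \ref{COLOUR} forces $E \geq R^k$, since a random colouring matches $ER^{-k}$ of the guesses on average. On the other hand, we impose congruences to $E$ pairwise coprime moduli, whose product must be less than $x$; this forces $E \ll \log x$. Consequently, no choice of system can take the argument beyond $k \ll \log_2 x/\log R$. Theorem \ref{GENERAL} comes within a factor $O(\log_4 x)$ of this limit, and that factor is the $\log_2 k$ in Lemma \ref{KAKEYA}.
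\end{rem}

\section{Application to the Problem of Erd\H{o}s and Mirsky}
We conclude by deducing the results stated in the introduction.

\begin{proof}[Proof of Theorem \ref{PATTERNS}]
a) Let $f := (\log\tau,\omega)$, which is flexible by Proposition \ref{EXAMPLES}. We have $f(\mbf{e}_{b-1}) = (\log b,1_{b>1})$ for each $b \geq 1$, and $f(2\mbf{e}_1 - \mbf{e}_3) = (0,1)$. Hence the vectors
\begin{equation*}
\mbf{w}_i := \mbf{e}_{b_i-1} + (t_i - 1_{b_i>1})(2\mbf{e}_1 - \mbf{e}_3)
\end{equation*}
satisfy $f(\mbf{w}_i) = (\log b_i,t_i)$ and $\|\mbf{w}_i\| \ll \log_2 x$. By Theorem \ref{GENERAL} a), there is an $n \in (x,3x/2]$ for which $\tau(n+i)/b_i$ and $\omega(n+i) - t_i$ are both independent of $i$.

b) Let $f := \omega \bmod 2$, so that $f(\mbf{e}_1)$ has order $2$. Extend the given signs by setting $\epsilon_{k+i} := -\epsilon_i$ for $1 \leq i \leq k$. Put $\mbf{w}_i := \mbf{0}$ if $\epsilon_i = 1$, and $\mbf{w}_i := \mbf{e}_1$ otherwise. If $c$ is small enough then Theorem \ref{GENERAL} b) applies with $2k$ in place of $k$. It yields an $n \in (x,3x/2]$ and a sign $\eta$ such that $(-1)^{\omega(n+i)} = \eta\epsilon_i$ for all $1 \leq i \leq 2k$. If $\eta = 1$ then $n$ has the required property, and if $\eta = -1$ then $n+k$ does.
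\end{proof}

\begin{proof}[Proof of Theorem \ref{RUN}]
The bound \eqref{LOWER} follows from Theorem \ref{PATTERNS} a), applied with $x/2$ in place of $x$ and with $b_i = 1$ and $t_i = 0$ for all $i$.

For the second assertion, define $x$ by $\log_2 x = Ck\log k\log_2 k$. When $k$ is large in terms of $C$, we have $\log_3 x \leq 2\log k$ and $\log_4 x \leq 2\log_2 k$. Then \eqref{LOWER} gives $K(x) \gg Ck$, so that $K(x) \geq k$ if $C$ is a sufficiently large absolute constant.
\end{proof}

\begin{thebibliography}{99}
\bibitem{And} J. Andreevski, \emph{A joint local limit theorem for prime divisor counting functions}, arXiv:2610.28328.
\bibitem{Dah} G. Dahia, \emph{Szemer\'{e}di's theorem with random differences and arithmetic Kakeya}, arXiv:2610.18859.
\bibitem{Ebe} S. Eberhard, \emph{Ratios of consecutive values of the divisor function}, J. Number Theory \textbf{281} (2026), 426--428.
\bibitem{EM} P. Erd\H{o}s and L. Mirsky, \emph{The distribution of values of the divisor function $d(n)$}, Proc. London Math. Soc. (3) \textbf{2} (1952), 257--271.
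\bibitem{EPS} P. Erd\H{o}s, C. Pomerance and A. S\'{a}rk\"{o}zy, \emph{On locally repeated values of certain arithmetic functions. III}, Proc. Amer. Math. Soc. \textbf{101} (1987), 1--7.
\bibitem{GGPY} D. A. Goldston, S. W. Graham, J. Pintz and C. Y. Y\i ld\i r\i m, \emph{Small gaps between almost primes, the parity problem, and some conjectures of Erd\H{o}s on consecutive integers}, Int. Math. Res. Not. (2011), no. 7, 1439--1450.
\bibitem{GR} B. Green and I. Z. Ruzsa, \emph{On the arithmetic Kakeya conjecture of Katz and Tao}, Period. Math. Hungar. \textbf{78} (2019), 135--151.
\bibitem{Guy} R. K. Guy, \emph{Unsolved Problems in Number Theory}, 3rd ed., Springer, 2004.
\bibitem{HB} D. R. Heath-Brown, \emph{The divisor function at consecutive integers}, Mathematika \textbf{31} (1984), 141--149.
\bibitem{Hil} A. Hildebrand, \emph{The divisor function at consecutive integers}, Pacific J. Math. \textbf{129} (1987), 307--319.
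\bibitem{LV} N. Lebowitz-Lockard and J. Vandehey, \emph{Arithmetic functions that remain constant on runs of consecutive integers}, J. Integer Seq. \textbf{26} (2023), Article 23.8.4.
\bibitem{Man} A. P. Mangerel, \emph{On the bivariate Erd\H{o}s-Kac theorem and correlations of the M\"{o}bius function}, Math. Proc. Cambridge Philos. Soc. \textbf{169} (2020), 547--605.
\bibitem{OEIS} OEIS Foundation, \emph{The On-Line Encyclopedia of Integer Sequences}, entry A006558.
\bibitem{OAI} OpenAI, \emph{Ordinary two-point correlations of multiplicative functions}, preprint, 2026.
\bibitem{SP} J.-C. Schlage-Puchta, \emph{The equation $\omega(n) = \omega(n+1)$}, Mathematika \textbf{50} (2003), 99--101.
\bibitem{Spa} V.-T. Sp\u{a}taru, \emph{Runs of consecutive integers having the same number of divisors}, PUMP J. Undergrad. Res. \textbf{6} (2023); arXiv:2301.04464.
\bibitem{Spi} C. A. Spiro, \emph{The frequency with which an integral-valued, prime-independent, multiplicative or additive function of $n$ divides a polynomial function of $n$}, Ph.D. thesis, University of Illinois, 1981.
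\bibitem{Tao} T. Tao, \emph{The logarithmically averaged Chowla and Elliott conjectures for two-point correlations}, Forum Math. Pi \textbf{4} (2016), e8.
\bibitem{TT} T. Tao and J. Ter\"{a}v\"{a}inen, \emph{Quantitative correlations and some problems on prime factors of consecutive integers}, arXiv:2512.01739.
\end{thebibliography}
\end{document}
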